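\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Breakdown of separatrices in convex algebraic billiards.\\ Positive topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The billiard inside a strictly convex curve is an area-preserving twist map. It is integrable for an ellipse, and it is an open question whether every other analytic table has positive topological entropy.

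We answer this question for algebraic tables, under an explicit condition on the branches of the complex curve. The condition holds for all nonsingular or nodal curves that avoid the two circular points at infinity, and for all convex images of the disc under univalent polynomials. The table need not be close to an ellipse.

We show that the separatrices of the resonance $1/q$ split for a set of integers $q$ with bounded gaps. These resonances are exponentially thin. We compute them by complex matching with an inner equation at the singularities of the Lazutkin parametrization, and we prove by a maximum principle that the Stokes constant does not vanish. A second continuation to the complex domain then shows that the separatrices cannot coincide.
\end{abstract}

\tableofcontents

\section{Introduction}

A billiard describes a point that moves along straight lines inside a planar domain and bounces elastically off its boundary $\Gamma$. In this paper $\Gamma$ is an \emph{oval}, that is, a regular real-analytic simple closed curve of positive curvature. The billiard map $f$ sends the position and angle of one impact to those of the next. It is an area-preserving twist map of the annulus $\Gamma\times[0,\pi]$. By an \emph{invariant circle} we mean a non-contractible invariant simple closed curve. By a theorem of Birkhoff, such a curve is a Lipschitz graph over $\Gamma$.

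If $\Gamma$ is an ellipse, then $f$ is integrable and its topological entropy is zero. The Birkhoff conjecture asserts that no other table is integrable. It was proved near ellipses in \cite{ADK16,KS18}, in a centrally symmetric setting in \cite{BM22}, and for integrals polynomial in the velocity in \cite{BM17,Glu21}. According to the recent preprints \cite{OAI26}, which we do not use, a table is an ellipse as soon as invariant circles foliate a neighborhood of the boundary of the annulus.

A stronger question is whether \emph{every oval other than an ellipse has positive topological entropy} (see the discussion in \cite{Gut12}). By a theorem of Angenent \cite{Ang92}, it suffices to find a rotation number that no invariant circle realizes. The absence of a foliation does not provide one. A gap between invariant circles may be a chain of islands bounded by unbroken separatrices, and these form invariant circles with the resonant rotation number. The ellipse itself has such a gap at rotation number $1/2$. One has to prove that separatrices split.

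Positive entropy is known for generic smooth tables \cite{Che04}, for generic analytic tables \cite{BFLS26}, and for classes of small perturbations of ellipses, by the Melnikov method \cite{DR96}. It also follows from \cite{Mat82,Ang92} when the curvature vanishes somewhere. These results do not decide the question for a prescribed oval. Our purpose is to decide it for algebraic ovals.

\subsection{The entropy of an algebraic billiard}

Assume that $\Gamma$ lies in an irreducible algebraic curve $C\subset\C P^2$, and let $\widehat C$ be the normalization of $C$. Each point of $\widehat C$ defines a \emph{branch} of $C$. In a suitable basis $e_1,e_2,e_3$ of $\C^3$, the branch is parametrized by
\begin{equation}\label{eq:branch}
\gamma(t)=\big(1,\ t^k(1+O(t)),\ t^l(1+O(t))\big),\qquad 0<k<l .
\end{equation}
Its center is $e_1$, and its tangent line joins $e_1$ and $e_2$. We call the branch \emph{ordinary} if $(k,l)=(1,2)$. Only finitely many branches are not ordinary. Recall that the \emph{circular points} are $I=(1,i,0)$ and $J=(1,-i,0)$ in the standard homogeneous coordinates. Our hypothesis is the following.

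\begin{enumerate}
\item[(H)] Every non-ordinary branch centered at $I$ or $J$ has $l<2k$. Every other non-ordinary branch either has $l>2k$, or has $\frac32k\le l<2k$ and is not tangent to the line at infinity.
\end{enumerate}

Thus, away from the circular points, we allow inflections of any order, arbitrary self-intersections, and ordinary cusps not tangent to the line at infinity.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an algebraic oval that satisfies \textup{(H)} and is not an ellipse. Then:
\begin{itemize}
\item There exist $N,q_0\ge1$ such that, among any $N$ consecutive integers larger than $q_0$, there is a $q$ for which $f$ has no invariant circle of rotation number $1/q$.
\item The billiard map $f$ has positive topological entropy.
\end{itemize}
\end{theorem}

By Katok's theorem \cite{Kat80}, these billiards have horseshoes. The hypothesis is easy to check on the usual families.

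\begin{corollary}\label{cor:examples}
The billiard in an oval $\Gamma$ has positive topological entropy in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Gamma$ lies in an irreducible nonsingular or nodal projective curve of degree at least $3$, and the leading form of its equation is not divisible by $X_1^2+X_2^2$.
\item $\Gamma$ is the image of the unit circle under a complex polynomial of degree at least $2$ that is univalent near the closed unit disc.
\end{enumerate}
\end{corollary}

Case (a) contains the ovals $X_1^2+X_2^2+X_1^4+X_2^4=c$ for all $c>0$. Case (b) contains Robnik's lima\c cons \cite{Rob83}, given by $\zeta+\lambda\zeta^2$, for all $0<\lambda<\frac14$.

\begin{remark}
The main role of \textup{(H)} is to ensure that certain Stokes constants do not vanish. We have not been able to remove it. For the algebraic ovals that violate \textup{(H)}, and for non-algebraic ovals, the question remains open in general.
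\end{remark}

\subsection{The strategy of the proof}

We use the scheme by which Baldom\'a, Giralt and Guardia \cite{BGG21} measure the breakdown of homoclinic orbits to $L_3$, and which originates in the work of Lazutkin \cite{Laz84} (see also \cite{Gel99}). A quantity that is exponentially small on the real line is continued towards the complex singularities of an averaged motion. There it becomes visible, and it is governed by an inner equation with no small parameter. In our problem the small parameter is $1/q$, and the continuation is carried out twice. The steps are the following.

\begin{enumerate}[label=\Alph*.]
\item The averaged motion is the gliding along $\Gamma$ at constant speed in Lazutkin's parameter. We show that it has complex singularities and describe the closest ones.
\item We derive the inner equation, which is the billiard in a monomial curve, and prove that its Stokes constant is not zero.
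\item By complex matching, we compute $f^q$ on orbits that pass at distance about $(\log q)/(2\pi q)$ from the singularities. There, after rescaling, it converges to an automorphism $F_\infty$ of $\C^2$.
\item We deduce that $f^q$ is a perturbed pendulum near the real domain, and we continue its invariant manifolds up to the region of Step C.
\item If these manifolds coincided, $F_\infty$ would have an invariant curve of a kind that no automorphism of $\C^2$ can have.
\end{enumerate}

Several ingredients have antecedents. The influence of the complex singularities of the Lazutkin parametrization on the resonances $1/q$ was studied numerically in \cite{MRT16}. Local branches and their monomial models are central in Glutsyuk's work \cite{Glu21}. Our Stokes constant is, up to a factor, the first \'Ecalle--Voronin coefficient of a parabolic germ (see \cite{Vor81}). The map $F_\infty$ is a composition of semistandard maps in the sense of \cite{Laz84}. Step E is a variant of Ushiki's argument \cite{Ush80} against saddle connections of entire maps.

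Section \ref{sec:form} restates Theorem \ref{thm:main} in Lazutkin's coordinates. Section \ref{sec:proof} goes through Steps A--E. The longer proofs are given in Sections \ref{sec:match}--\ref{sec:manifolds}, and two auxiliary lemmas are proved in the appendix.

\section{The billiard near the boundary as a singular limit}\label{sec:form}

Let $[\cdot,\cdot,\cdot]$ denote the determinant in $\C^3$. For a local lift $\gamma(t)$ of the curve to $\C^3$, set
\begin{equation}\label{eq:dx}
dx=c\,[\gamma,\gamma',\gamma'']^{2/3}\big([\gamma,\gamma',I]\,[\gamma,\gamma',J]\big)^{-1/2}dt .
\end{equation}
The sixth power of this form depends neither on the lift nor on the parameter, and it is meromorphic on $\widehat C$. On $\Gamma$ we have $dx=c\,\kappa_\Gamma^{2/3}ds$, where $\kappa_\Gamma$ is the curvature, so $x$ is Lazutkin's parameter \cite{Laz73}. We choose $c>0$ so that $x\in\R/\Z$.

Take $x$ as the parameter and normalize the lift by $[\gamma,\gamma',\gamma'']=1$. Then $\gamma'''=Q_1\gamma'+Q_0\gamma$ for some functions $Q_0,Q_1$, and $[\gamma,\gamma',I][\gamma,\gamma',J]$ is constant. The function
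\begin{equation}\label{eq:pencil}
\mathbf p\longmapsto\partial_x\log[\gamma,\gamma',\mathbf p]=\frac{[\gamma,\gamma'',\mathbf p]}{[\gamma,\gamma',\mathbf p]}
\end{equation}
is a projective coordinate on the pencil of lines through $\gamma(x)$. It is infinite on the tangent and takes opposite values on the lines through $I$ and $J$. The billiard reflection is the projective involution that fixes the tangent and exchanges these two lines. Hence it changes the sign of \eqref{eq:pencil}.

Write $\gamma(x+y)=d_0\gamma(x)+d_1\gamma'(x)+d_2\gamma''(x)$. The value of \eqref{eq:pencil} at $\gamma(x+y)$ is $-2/U(x,y)$, where
\[
U(x,y)=2d_2/d_1=y-\tfrac1{12}Q_1(x)y^3+O(y^4).
\]
So an orbit with impacts $x_n$ and steps $y_n=x_{n+1}-x_n$ satisfies $U(x_n,y_n)+U(x_n,-y_{n-1})=0$. Solving for $y_n$ gives
\begin{equation}\label{eq:map}
f(x,y)=\big(x+y,\ y+R(x+y,y)\big),\qquad R(x,y)=O(y^4).
\end{equation}
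In these coordinates the invariant area form is a constant multiple of $y(1+O(y))\,dx\wedge dy$.

\begin{theorem}\label{thm:resonances}
Let $\Gamma$ be as in Theorem \ref{thm:main}. There exist $N\ge1$, distinct $\alpha_1,\dots,\alpha_N\in\R/\Z$ and non-zero constants $\Theta_1,\dots,\Theta_N\in\C$ with the following property. Put
\[
\Sigma(q)=\sum_{\nu=1}^N\Theta_\nu e^{-2\pi iq\alpha_\nu}.
\]
For every $c_0>0$, if $q$ is large enough and $|\Sigma(q)|\ge c_0$, then $f$ has no invariant circle of rotation number $1/q$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:examples}}

The vector $(\Sigma(q),\dots,\Sigma(q+N-1))$ is the image of $(\Theta_\nu e^{-2\pi iq\alpha_\nu})_\nu$ under a fixed invertible Vandermonde matrix. Its norm is therefore bounded below independently of $q$, and the first statement follows from Theorem \ref{thm:resonances}.

Angenent's theorem \cite{Ang92} says that an area-preserving twist map of the closed annulus with zero topological entropy has an invariant circle for every rotation number strictly between those of the two boundaries. This gives the second statement.

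In case (a) of the corollary, all branches have $k=1$ and none is centered at $I$ or $J$, so (H) holds. In case (b), let $g$ be the polynomial, of degree $n$, with $g(0)=0$. In the coordinates $X_1\pm iX_2$ the curve is $\zeta\mapsto(g(\zeta),\bar g(1/\zeta))$. The first component has critical points only in $|\zeta|>1$ and the second only in $|\zeta|<1$, so $k=1$ for $\zeta\ne0,\infty$. The two remaining branches are centered at $I$ and $J$ and have $(k,l)=(n,n+1)$. Hence (H) holds and the curve is not a conic. \qed

\section{Proof of Theorem \ref{thm:resonances}}\label{sec:proof}

Constants in the estimates do not depend on $q$. Unless stated otherwise, $o(1)$ refers to $q\to\infty$.

\subsection{Analytic continuation of the Lazutkin parametrization}

To the branch \eqref{eq:branch} we attach the exponents
\[
(\lambda_1,\lambda_2,\lambda_3)=(0,k,l)-\tfrac{k+l}3(1,1,1).
\]
Their sum is zero and $\lambda_2=(2k-l)/3$. Let $j_I=1$ if $I$ is the center of the branch, $j_I=2$ if $I$ is another point of its tangent, and $j_I=3$ otherwise. Define $j_J$ in the same way. At $t=0$, the determinant $[\gamma,\gamma',\gamma'']$ has order $k+l-3$, and $[\gamma,\gamma',e_j]$ has order $k+l-1$, $l-1$, $k-1$ for $j=1,2,3$. Therefore $dx$ is $t^{m-1}dt$ times a non-vanishing holomorphic function, where $m=\frac12(\lambda_{j_I}+\lambda_{j_J})$. The possible values are
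\[
\begin{array}{c|ccccc}
\{j_I,j_J\}&\{3,3\}&\{2,3\}&\{2,2\}&\{1,3\}&\{1,2\}\\ \hline
m&\lambda_3>0&-\lambda_1/2>0&\lambda_2&-\lambda_2/2&-\lambda_3/2<0
\end{array}
\]
and in the case $\{2,2\}$ the tangent is the line at infinity.

An ordinary point with $m>0$ has $m=1$ or $m=\frac12$. We call it \emph{regular} or \emph{isotropic}, respectively. By (H), a non-ordinary point either has $m<0$ or satisfies
\begin{equation}\label{eq:types}
m\in\Big\{\lambda_3,\ \frac{\lambda_2+\lambda_3}2\Big\},\qquad b\ne a,\qquad b\ge \frac a2,\qquad\text{where } a=\lambda_2-\lambda_1,\quad b=\lambda_3-\lambda_2 .
\end{equation}
In the latter case we call it \emph{singular}. Let $\chi:\R/\Z\to\widehat C$ be the parametrization of $\Gamma$ by $x$. We give each $x$ the same name as its image $\chi(x)$.

\begin{proposition}\label{prop:strip}
There is $0<A<\infty$ such that $\chi$ extends holomorphically to $|\Im x|<A$ and continuously to $|\Im x|\le A$. All points of the closed strip are regular or isotropic, and $\chi$ is holomorphic there, except for a finite non-empty set of singular points $x_\nu^*=\alpha_\nu-iA$, $\nu=1,\dots,N$ (modulo $1$), and their conjugates. Near $x^*_\nu$, the parameter $t$ is a holomorphic function of $(x-x_\nu^*)^{1/m}$ with a simple zero.
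\end{proposition}

\begin{proof}
Let $C^\circ\subset\widehat C$ be the set of regular and isotropic points. Its complement is finite. Let $|\Im x|<A$ be the largest strip on which $\chi$ is holomorphic with values in $C^\circ$. The metric $|dx|$ is complete on the set where $m>0$, and $\chi$ preserves lengths.

Suppose that $A=\infty$. Then every path of finite length in $C^\circ$ that starts on $\Gamma$ lifts to $\C/\Z$. So there are no singular points, because they are at finite distance and would lie in the image of $\chi$. Also, the $r$-neighborhood of $\Gamma$ has area at most $2r$. This excludes points with $m<0$, near which area grows quadratically. Thus all branches are ordinary. If $d$ and $g$ are the degree and genus of $C$, counting the zeros of the Wronskian gives Pl\"ucker's formula $\sum(k+l-3)=3d+6g-6$. Hence $d=2$, which we have excluded.

So $A<\infty$. By completeness, $\chi$ extends continuously to the closed strip, with values where $m>0$. Near a boundary point $x^*$, integrating \eqref{eq:dx} shows that $x-x^*$ is $t^m$ times a non-vanishing holomorphic function of $t$. Hence singular boundary points are isolated, and $\chi$ is holomorphic at the other ones. A singular point exists because $A$ is maximal. The singular set is symmetric because $\Gamma$ is real.
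\end{proof}

Formula \eqref{eq:map} extends holomorphically, for small $y$, to all regular points. The finitely many isotropic points are only apparent singularities of the dynamics.

\begin{lemma}\label{lem:isotropic}
Every isotropic point $x^\circ$ is the center of a disc $D$ that carries a holomorphic map $\tilde f$ of the form \eqref{eq:map}. Over each compact subset of $D\setminus\{x^\circ\}$, and for small $y$, the map $f$ is conjugate to $\tilde f$ by a holomorphic change $(x,y)\mapsto(x+\frac y2+O(y^2),\,y+O(y^3))$.
\end{lemma}

The proof is in Appendix \ref{app:iso}. From now on, an orbit that comes near $x^\circ$ is continued with $\tilde f$ until it has moved away. The result does not depend on the moments at which we switch, so it is holomorphic in the initial condition.

Consequently, if $y=O(1/q)$ and an orbit stays at a fixed distance from the singular points, then after $n=O(q)$ iterates
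\begin{equation}\label{eq:free}
x_n=x_0+ny_0+O(q^{-2}),\qquad y_n=y_0+O(q^{-3}),
\end{equation}
provided that both ends are read in the coordinates $(x,y)$.

\subsection{The inner equation}

Fix a singular point $x^*_\nu$ and translate it to $x=0$. For small $\varrho>0$, the lift $\gamma$ is holomorphic in the sector
\[
\mathcal S=\{0<|x|<4\varrho,\ -\tfrac\pi4<\arg x<\tfrac{5\pi}4\}.
\]
Define
\[
P(w)=\prod_{j=1}^3(w-\lambda_j),\qquad
\Delta(s)=\sum_{j=1}^3\frac{e^{\lambda_js}}{P'(\lambda_j)}=\frac{s^2}2+O(s^4),\qquad
W(s)=\frac{\Delta'(s)}{\Delta(s)}=\frac2s+O(s).
\]

\begin{proposition}\label{prop:inner}
There are $c_1,C_1>0$ such that $R$ is holomorphic for $x\in\mathcal S$, $|y|\le c_1|x|$, and
\begin{equation}\label{eq:Rbound}
|R(x,y)|\le C_1|y|^4|x|^{-3}.
\end{equation}
As $x\to0$, the function $x^{-1}R(x,x\upsilon)$ converges uniformly on $|\upsilon|\le c_1$ to a function $R_0(\upsilon)$. The \emph{inner equation}
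\begin{equation}\label{eq:inner}
\xi_{n+1}-2\xi_n+\xi_{n-1}=\xi_nR_0\big(1-\xi_{n-1}/\xi_n\big)
\end{equation}
is equivalent, when consecutive ratios are close to $1$, to
\begin{equation}\label{eq:innerW}
W(s_n)+W(-s_{n-1})=2m,\qquad s_n=\tfrac1m\log(\xi_{n+1}/\xi_n).
\end{equation}
\end{proposition}

\begin{proof}
The $j$-th component of the normalized lift is $x^{1+\lambda_j/m}$ times a non-vanishing holomorphic function of $x^{1/m}$. So, up to a diagonal linear map, the curve $\xi\mapsto\gamma(x\xi)$ converges near $\xi=1$ to $\gamma_0(\xi)=(\xi^{1+\lambda_j/m})_j$.

Linear maps do not change $U$. Hence $x^{-1}U(x,x\upsilon)$ converges on a fixed disc, and so does $x^{-1}R(x,x\upsilon)$ by the implicit function theorem. The Schwarz lemma gives \eqref{eq:Rbound}.

Finally, $[\gamma_0(\xi),\gamma_0'(\xi),\gamma_0(\tilde\xi)]$ is a constant multiple of $\xi\tilde\xi\,\Delta(s)$, with $s=\frac1m\log(\tilde\xi/\xi)$. So the coordinate \eqref{eq:pencil} for $\gamma_0$ equals $(m-W(s))/(m\xi)$, and this gives \eqref{eq:innerW}.
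\end{proof}

\begin{theorem}\label{thm:inner}
There is $\kappa_0>0$ such that, for $\Im z\ge\kappa_0$, equation \eqref{eq:inner} has a unique solution with $\xi_n-z-n\to0$ as $n\to-\infty$. As $n\to+\infty$ it satisfies
\[
\xi_n-(1+E_0(z))(z^+(z)+n)\to0 .
\]
The functions $E_0$ and $z^+-z$ are holomorphic, are $1$-periodic, and tend to zero as $\Im z\to\infty$. Moreover,
\[
E_0(z)=\Theta e^{2\pi iz}+O(e^{-4\pi\Im z})\qquad\text{with}\quad\Theta\neq0 .
\]
\end{theorem}

The solutions are constructed in Section \ref{sec:match}, and $\Theta\ne0$ is proved in Section \ref{sec:stokes}. The Stokes constant $\Theta$ of $x_\nu^*$ is the number $\Theta_\nu$ in Theorem \ref{thm:resonances}.

\subsection{A first order of the return map near the singularities}

The next theorem, also proved in Section \ref{sec:match}, describes an orbit that passes by a singular point $x^*$. Let $n_0=\lfloor\varrho q\rfloor$.

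\begin{theorem}\label{thm:match}
Let $|qy-1|\le\frac1{20}$, $|\Re z|\le1$ and $\kappa_0+2\le\Im z\le\varrho q/2$. For large $q$, the orbit of $(x^*+y(z-n_0),y)$ is defined for $2n_0$ iterates. It ends at a point $(\hat x,\hat y)$ with
\[
\hat y=y(1+E),\qquad \hat x=x^*+yz+n_0\hat y+O\Big(\frac1{q\Im z}\Big),
\]
where, uniformly in $z$ and $y$,
\[
E=(\Theta+o(1))e^{2\pi iz}+O(e^{-4\pi\Im z}+q^{-2}).
\]
\end{theorem}

Choose the origin of $x$ so that the segment $\Re x=0$, $|\Im x|\le A$ consists of regular points. This does not change $|\Sigma(q)|$. Order the singular points by $0<\alpha_1<\dots<\alpha_N<1$, and take $\varrho$ small compared with the distances between this segment, the singular points and the isotropic points.

We prove Theorem \ref{thm:resonances} by contradiction. \emph{From now on, $q\to\infty$ along a sequence for which $|\Sigma(q)|\ge c_0$ and $f$ has an invariant circle $\mathcal I_q$ of rotation number $1/q$.} Passing to a subsequence, we may assume that
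\[
\Theta_\nu e^{-2\pi iq\alpha_\nu}\to \beta_\nu,\qquad \beta:=\beta_1+\dots+\beta_N\ne0 .
\]
We study the return map $F=f^q-(1,0)$ in the coordinates
\[
z=\frac xy,\qquad\eta=q(qy-1),
\]
on the boxes
\[
B_K=\{|\Re z|\le K,\ |\Im z|\le h+K,\ |\eta|\le K\},\qquad h=qA-\frac{\log q}{2\pi}.
\]
Its limit will be $F_\infty=L\circ K_N\circ\dots\circ K_1$, where
\[
L(z,\eta)=(z+\eta,\eta),\qquad
K_\nu(z,\eta)=(z,\eta)+\beta_\nu e^{2\pi i(z+x_\nu^*\eta)}\,(-x_\nu^*,1).
\]
Each $K_\nu$ preserves $z+x_\nu^*\eta$, so it is a shear. Thus $F_\infty$ is an automorphism of $\C^2$.

\begin{proposition}\label{prop:return}
Fix $K$. For large $q$, the map $F$ is holomorphic on $B_K$, and $F-\mathrm{Id}$ is bounded there uniformly in $q$. On the half $\Im z\le0$ we have, uniformly,
\[
F(z,\eta)=F_\infty(z+ih,\eta)-(ih,0)+o(1).
\]
\end{proposition}

\begin{proof}
By symmetry it suffices to consider $\Im z\le0$. We follow the quantities $z_n-n$ and $\eta_n$ along the orbit. By \eqref{eq:free}, they change by $O(1/q)$ on the stretches that stay away from the singular points.

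Suppose that they have changed by a bounded amount when the orbit approaches $x_\nu^*$, and denote their current values by $z,\eta$. Since $1/y=q-\eta+O(1/q)$, the phase to be used in Theorem \ref{thm:match} is, modulo $1$,
\[
z_\nu=z-x_\nu^*/y=z-qx_\nu^*+x_\nu^*\eta+o(1).
\]
In particular $\Im z_\nu\ge\frac1{2\pi}\log q-O(1)$. By Theorem \ref{thm:match} and the choice of $h$, the passage increases $\eta$ by
\[
qE+o(1)=\beta_\nu e^{2\pi i(z+ih+x_\nu^*\eta)}+o(1),
\]
which is bounded. It increases $z$ by
\[
x_\nu^*\big(1/\hat y-1/y\big)+O\big(|E|\Im z_\nu+1/\Im z_\nu\big)=-x_\nu^*\,qE+o(1).
\]
If $\Im z_\nu>\varrho q/2$, the same formulas hold by \eqref{eq:free}, all terms being $o(1)$. So the passage acts as $K_\nu$, and we can continue by induction on $\nu$. After $q$ iterates we subtract $1$ from $x$. This contributes $q-1/y=\eta+o(1)$ to $z$, which is the map $L$.
\end{proof}

\subsection{The resonance and its invariant manifolds}

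On the real line, the error $o(1)$ in Proposition \ref{prop:return} is much larger than the resonance. To turn it into a relative error we use that $F$ commutes with $f$.

\begin{lemma}\label{lem:box}
Fix $K$. For large $q$ there are real-analytic coordinates $(Z,Y)=(z,\eta)+O(1/q)$ on $B_K$ in which $f(Z,Y)=(Z+1,Y)$.
\end{lemma}

The proof is in Appendix \ref{app:box}. Put
\[
\varepsilon^2=4\pi|\beta|e^{-2\pi h}=4\pi|\beta|\,q\,e^{-2\pi Aq},\qquad
\sigma(\theta)=\varepsilon\cosh\frac{\Im\theta}2 .
\]

\begin{proposition}\label{prop:pendulum}
There are real-analytic coordinates $(\theta,p)=(2\pi z+\arg(i\beta),\,2\pi\eta)+o(1)$ in which $f$ is the translation by $(2\pi,0)$ and, for $|\Im\theta|\le2\pi h$ and $|p|\le10$,
\begin{equation}\label{eq:pendulum}
\begin{gathered}
F(\theta,p)=(\theta+p+r_1,\ p+\varepsilon^2\sin\theta+r_2),\\
|r_1|\le C\sigma^2,\qquad |r_2|\le C\sigma^2\big(o(1)+\sigma^2+|p|\big).
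\end{gathered}
\end{equation}
The origin is a hyperbolic fixed point of $F$. The circle $\mathcal I_q$ contains an arc from $(0,0)$ to $(2\pi,0)$ with no other fixed point.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:box} with $K$ large, and write $F(Z,Y)=(Z+\mathcal A,Y+\mathcal B)$. The functions $\mathcal A,\mathcal B$ are $1$-periodic in $Z$ and uniformly bounded for $|\Im Z|\le h+1$, $|Y|\le3$. Estimating their Fourier coefficients, with $\epsilon=e^{2\pi(|\Im Z|-h)}\le1$, gives
\begin{align*}
\mathcal A&=\mathcal A_0(Y)+O(\epsilon),\\
\mathcal B&=\mathcal B_0(Y)+e^{-2\pi h}\big(\mathcal B_1(Y)e^{2\pi iZ}+\overline{\mathcal B_1(\bar Y)}e^{-2\pi iZ}\big)+O(\epsilon^2).
\end{align*}
We compute the coefficients on $\Im Z=-h$ by Proposition \ref{prop:return}. This gives $\mathcal A_0(Y)=Y+o(1)$ and $\mathcal B_1(0)=\beta+o(1)$.

The circle $\mathcal I_q$ contains a $q$-periodic orbit, whose steps are $1/q+O(q^{-3})$ by \eqref{eq:free}. Since $f$ preserves the order on $\mathcal I_q$, every point of the circle has $y=O(1/q)$ and $|x_q-x_0-1|\le(1+o(1))/q$. Using \eqref{eq:free} again, we get $|\eta|\le1+o(1)$ on $\mathcal I_q$.

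Up to a constant, the area form is $\rho\,dZ\wedge dY$, where $\rho$ is $1$-periodic in $Z$ and $\rho=1+O(1/q)$ on bounded complex sets. On the cylinder $Z\in\R/\Z$, the map $F$ preserves this form and the circle $\mathcal I_q/f$. So its flux through each real circle $Y=\mathrm{const}$ vanishes:
\[
\int_0^1(1+\partial_Z\mathcal A)\int_Y^{Y+\mathcal B}\rho(Z+\mathcal A,s)\,ds\,dZ=0 .
\]
By analyticity this also holds for complex $Y$. It reads $\int_0^1\mathcal B\,(1+O(1/q))\,dZ=0$, whence $\mathcal B_0=O(e^{-2\pi h}/q)$. Taking $\theta=2\pi Z+\arg(i\beta)$ and $p=2\pi\mathcal A_0(Y)$, we obtain \eqref{eq:pendulum}.

By \eqref{eq:pendulum} and Cauchy estimates, $F$ has exactly two real fixed points modulo $2\pi$. They have $p=O(\varepsilon^2)$ and $\theta=o(1)$ or $\theta=\pi+o(1)$. Their multipliers are $1\pm\varepsilon(1+o(1))$ and $1\pm i\varepsilon(1+o(1))$, respectively. We translate the first one to the origin, which preserves the form \eqref{eq:pendulum}.

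A fixed point with non-real multipliers cannot lie on a Lipschitz graph on which $F$ preserves the order. So the fixed points on $\mathcal I_q$ are the points $(2\pi j,0)$.
\end{proof}

The separatrix of the pendulum is $p=v(\theta):=2\varepsilon\sin\frac\theta2$. Given a small $\sigma_0>0$, define $H>0$ by $\varepsilon\cosh\frac H2=\sigma_0$, and set
\[
\DD=\{\theta\in\C:\ |\Re\theta|<\tfrac{3\pi}2,\ |\Im\theta|+(\Re\theta)^2<H\}.
\]

\begin{theorem}\label{thm:graphs}
For every $\delta>0$ there is $\sigma_0>0$ such that, for large $q$, the following holds. There are real-analytic functions $\psi^{\mathrm u}$ on $\DD$ and $\psi^{\mathrm s}$ on $\DD+2\pi$ with
\[
|\psi^{\mathrm{u,s}}-v|\le\delta|v|,
\]
whose graphs are mapped into themselves by $F^{-1}$ and by $F$, respectively. Over the real axis, these graphs are arcs of the unstable manifold of $(0,0)$ and of the stable manifold of $(2\pi,0)$.
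\end{theorem}

This is proved in Section \ref{sec:manifolds}. The proof uses only \eqref{eq:pendulum} and the fact that these two points are fixed.

\subsection{The breakdown of the separatrices}

The obstruction to a connection is the following lemma.

\begin{lemma}\label{lem:ushiki}
There is $\delta_0>0$ with the following property. Let
\[
\mathcal T=\{|t|>t_0,\ |\arg t-\tfrac\pi2|<\tfrac{9\pi}8\}
\]
be a sector of the Riemann surface of the logarithm. Let $\Lambda:\mathcal T\to\C^2$ be an injective holomorphic immersion, and let $g$ be holomorphic on $\mathcal T$ with $|g|\le\delta_0$. Then no automorphism $\Phi$ of $\C^2$ satisfies $\Phi(\Lambda(t))=\Lambda(t+1+g(t))$ for all $t$ at distance more than $2$ from $\partial\mathcal T$.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ exists, and write $\hat t=t+1+g(t)$. The germs of smooth complex curves in $\C^2$ form a one-dimensional complex manifold, which is Hausdorff by the identity theorem. Let $X$ be the connected component that contains the germs of $\Lambda$. Then $\mathcal T$ embeds in $X$, and $\Phi$ acts on $X$ as an automorphism.

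The forward orbit $(t_n)$ of a large positive $t$ moves arbitrarily far from $\partial\mathcal T$ with bounded steps. So the Poincar\'e distance in $\mathcal T$ between $t_n$ and $t_{n+1}$ tends to zero. If $X$ were hyperbolic, their distance in $X$ would be a positive constant, which contradicts the Schwarz lemma. Also, $X$ is not compact, because it is immersed in $\C^2$. Hence its universal cover is $\C$.

Lift the embedding of $\mathcal T$ to an injective holomorphic function $\tau:\mathcal T\to\C$. The automorphism lifts to an affine map, so $\tau(\hat t)=\mu_1\tau(t)+\mu_0$ for some constants $\mu_0,\mu_1$.

Let $t\to\infty$ with $|\arg t-\frac\pi2|\le\frac{17\pi}{16}$. Cauchy's estimate gives $g'(t)\to0$, and Koebe's distortion theorem gives $\tau'(s)/\tau'(t)\to1$ uniformly for $|s-t|\le2$. Differentiating the functional equation, we find $\mu_1=1$. Then $\mu_0\ne0$ by injectivity, and $\tau'(t)=\mu_0(1+O(\delta_0))$. Integrating, $\tau(t)=\mu_0t(1+O(\delta_0))$ for large $t$ in this subsector.

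For large $r$, the subsector contains two disjoint copies of the disc $|t+ir|\le r/10$. If $\delta_0$ is small, Rouch\'e's theorem shows that $\tau$ takes the value $-ir\mu_0$ in both. This contradicts injectivity.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:resonances}]
We may assume that $F$ moves the points of the arc in Proposition \ref{prop:pendulum} from $(0,0)$ towards $(2\pi,0)$. Otherwise we use the coordinates $(2\pi-\theta,-p)$. They preserve \eqref{eq:pendulum} and exchange the two ends of the strip, and at the upper end the limit of $F$ is the complex conjugate of $F_\infty$.

The arc is a graph over $x$, and $x$ is monotone along the real graphs of Theorem \ref{thm:graphs}. So the arc contains the graph of $\psi^{\mathrm u}$ over $[0,\frac{3\pi}2)$ and that of $\psi^{\mathrm s}$ over $(\frac\pi2,2\pi]$. Hence $\psi^{\mathrm u}=\psi^{\mathrm s}$ on a real interval, and therefore on the convex set $\DD\cap(\DD+2\pi)$. Together they define one holomorphic function.

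Replace $\theta$ by $\theta-2i\log(1/\varepsilon)$. This shift differs from $-2\pi ih$ by a constant. By Proposition \ref{prop:return}, $F$ then converges to an automorphism $\Phi$ of $\C^2$. By Montel's theorem, along a subsequence the graphs converge to the graph of a holomorphic function
\[
\psi(\theta)=-ie^{i\theta/2}(1+O(\delta)),\qquad-\tfrac{3\pi}2<\Re\theta<\tfrac{7\pi}2,\quad\Im\theta>H_0,
\]
for some $H_0$. By \eqref{eq:pendulum}, the first component of $\Phi(\theta,\psi(\theta))$ is $\hat\theta=\theta+\psi(\theta)+O(|e^{i\theta}|)$.

The identity $\Phi(\theta,\psi(\theta))=(\hat\theta,\psi(\hat\theta))$ holds on the stable part of the graph. By analytic continuation it holds for $-\frac{5\pi}4<\Re\theta<\frac{13\pi}4$ and large $\Im\theta$. In the variable $t=2e^{i\pi-i\theta/2}$, this half-strip is a sector $\mathcal T$, and $\hat t=t+1+O(\delta)$. For small $\delta$ this contradicts Lemma \ref{lem:ushiki}.
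\end{proof}

\section{Matching with the inner equation}\label{sec:match}

In this section we prove Theorem \ref{thm:match}, and Theorem \ref{thm:inner} except for the claim $\Theta\ne0$. We put $x^*=0$ and $\kappa=\Im z$.

\subsection{A priori estimates and the inner solutions}

Let $|qy-1|\le\frac1{10}$, $|\Re z|\le3$ and $\kappa_0\le\kappa\le\varrho q$. Index the orbit so that $(x_{-n_0},y_{-n_0})=(y(z-n_0),y)$, and set $\xi_n=x_n/y$ and $\upsilon_n=\xi_{n+1}-\xi_n$. Suppose that, up to some index not exceeding $n_0+1$,
\begin{equation}\label{eq:boot}
|\xi_n-z-n|\le\tfrac14|z+n|,\qquad|\upsilon_{n-1}-1|\le\tfrac12 .
\end{equation}
Then $x_n\in\mathcal S$, and \eqref{eq:Rbound} gives $|\upsilon_n-\upsilon_{n-1}|\le C|z+n|^{-3}$. Summing twice,
\begin{equation}\label{eq:apriori}
\begin{aligned}
|\upsilon_n-1|&\le C|z+n|^{-2},& |\xi_n-z-n|&\le C|z+n|^{-1}&&\text{for }n\le0,\\
|\upsilon_n-1|&\le C\kappa^{-2},& |\xi_n-z-n|&\le C\kappa^{-1}+Cn\kappa^{-2}&&\text{for }n\ge0.
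\end{aligned}
\end{equation}
For large $\kappa_0$ these bounds imply \eqref{eq:boot} at the next index, so they hold along the whole orbit.

The function $E(z,y)=\upsilon_{n_0}-1$ is holomorphic and $O(\kappa^{-2})$. Summing from the other end, we obtain
\begin{equation}\label{eq:exit}
|\upsilon_n-1-E|\le C|z+n|^{-2},\qquad \xi_n=z+n(1+E)+O(\kappa^{-1})\qquad(0\le n\le n_0).
\end{equation}
The case $n=n_0$ is the formula for $\hat x$ in Theorem \ref{thm:match}.

Now let $q\to\infty$ with $z$ in a compact set. By Proposition \ref{prop:inner}, every subsequential limit of $(\xi_n)$ solves \eqref{eq:inner} and satisfies \eqref{eq:apriori}.

To prove uniqueness, let $d_n$ be the difference of two solutions with $\xi_n-z-n\to0$ as $n\to-\infty$. For very negative $n$,
\[
|d_{n+1}-2d_n+d_{n-1}|\le C|n|^{-3}(|d_n|+|d_{n-1}|).
\]
Summing twice gives $\sup_{j\le n}|d_j|\le C|n|^{-1}\sup_{j\le n}|d_j|$, so $d=0$.

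Thus the whole family converges to the inner solution, which is holomorphic in $z$. By uniqueness $\xi_n(z+1)=\xi_{n+1}(z)$, and this extends the solution to all $\Re z$. By \eqref{eq:exit}, $E(z,y)\to E_0(z)$ locally uniformly in $z$ and uniformly in $y$. The same estimate gives the behavior as $n\to+\infty$, with $E_0=O(\kappa^{-2})$ and $z^+-z=O(\kappa^{-1})$. Both functions are $1$-periodic, so they are power series in $e^{2\pi iz}$ without constant term.

\subsection{End of the proof of Theorem \ref{thm:match}}

We use that $E$ is almost periodic, as in \cite{Laz84}. At both ends of the orbit, $|x_n|$ is bounded below, so one iterate multiplies the step by $1+O(q^{-3})$. Hence the orbit with parameters $(z,y)$, shifted by one index, is the orbit with parameters
\[
y_1=y(1+O(q^{-3})),\qquad z_1=z+1+O(q^{-2}),
\]
and $E(z_1,y_1)=E(z,y)+O(q^{-3})$. On a slightly smaller domain, Cauchy's estimates bound $\partial_zE$ and $y\partial_yE$ by $C\kappa^{-2}$. Therefore
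\begin{equation}\label{eq:almost}
E(z+1,y)-E(z,y)=O(q^{-2}\kappa^{-2}+q^{-3}).
\end{equation}

For $z$ as in the theorem, write
\[
E(z,y)=\oint\frac{E(s,y)\,ds}{e^{2\pi i(s-z)}-1},
\]
where the contour bounds the rectangle $|\Re(s-z)|\le\frac12$, $\kappa_0+1\le\Im s\le\varrho q-1$. By \eqref{eq:almost}, the two vertical sides together contribute $O(q^{-2})$. So does the upper side, where $E=O(q^{-2})$.

On the lower side, the kernel is $e^{2\pi i(z-s)}+O(e^{-4\pi\kappa})$ and $E(s,y)=E_0(s)+o(1)$. This side contributes $(\Theta+o(1))e^{2\pi iz}+O(e^{-4\pi\kappa})$. \qed

\section{The Stokes constant does not vanish}\label{sec:stokes}

We show that $\Im(z^+-z)$ has constant sign on almost half a period. This is only possible if its first harmonic is present.

\subsection{Reduction to one dimension}

Let $w_n=W(s_n)$ along the inner solution. Then $w_n=2m\xi_n/\upsilon_n+m+O(\upsilon_n/\xi_n)$. By \eqref{eq:apriori} and \eqref{eq:exit},
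\begin{equation}\label{eq:wasym}
\begin{aligned}
w_n-2m(z+n)-m&\to0&&\text{as } n\to-\infty,\\
w_n-2m(z^++n)-m&\to0&&\text{as } n\to+\infty,\\
w_0-2mz-m&\to0&&\text{as }\Im z\to\infty,\ |\Re z|\le3 .
\end{aligned}
\end{equation}
Since $\sum\lambda_j=0$, we have $\Delta'-\lambda_1\Delta=(e^{\lambda_3s}-e^{\lambda_2s})/b=e^{-\lambda_1s/2}\,\frac2b\sinh\frac{bs}2$. In the same way,
\begin{equation}\label{eq:factor}
W(s)-\lambda_j=e^{-\lambda_js/2}\,\frac{\omega_j(s)}{\Delta(s)},\qquad \omega_j\text{ odd},\quad\omega_j'(0)=1 .
\end{equation}
Define
\[
G(w)=\frac1b\log\frac{w-\lambda_2}{w-\lambda_3}-\frac1a\log\frac{w-\lambda_1}{w-\lambda_2}.
\]
Then $G'=-(a+b)/P$, and $G(w)=\frac{a+b}{2w^2}(1+O(w^{-2}))$ at infinity. By \eqref{eq:factor}, $G(W(s))$ is even in $s$. So \eqref{eq:innerW} gives
\begin{equation}\label{eq:Gstep}
G(w_n)=G(2m-w_{n+1}).
\end{equation}

\begin{lemma}\label{lem:area}
One has $dz^+/dz=(1+E_0)^{-3}$. In particular, $\Theta\ne0$ if and only if the coefficient of $e^{2\pi iz}$ in $z^+-z$ is not zero.
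\end{lemma}

\begin{proof}
Let $\varpi(w)=((w-\lambda_{j_I})(w-\lambda_{j_J}))^{-3/2}$, with $\varpi\sim w^{-3}$ at infinity. The form $\varpi\,dw=-\varpi P\,dG/(a+b)$ is invariant under $w\mapsto2m-w$. By \eqref{eq:factor}, $(\varpi P)(W(s))$ is $e^{3ms/2}$ times an even function of $s$. Hence
\[
\varpi(W(s))\,dW(s)=e^{3ms}\,\varpi(W(-s))\,d(W(-s)).
\]
Since $e^{ms_n}=\xi_{n+1}/\xi_n$, the quantity $\xi_n^3\varpi(w_n)\partial_zw_n$ does not depend on $n$. Equating its limits as $n\to\pm\infty$, by \eqref{eq:wasym}, proves the lemma.
\end{proof}

\subsection{An invariant harmonic function}

For $w$ in the upper half-plane $\HH$, let $\varphi_1(w)$ and $\varphi_2(w)$ be the angles under which $[\lambda_1,\lambda_2]$ and $[\lambda_2,\lambda_3]$ are seen from $w$. Then
\[
\Im G=\varphi_1/a-\varphi_2/b .
\]
By the Schwarz--Christoffel formula, $G$ maps $\HH$ conformally onto the strip $-\pi/b<\Im\zeta<\pi/a$ slit along $[0,\infty)$.

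Let $\Omega\subset\HH$ be the preimage of the strip $0<\Im\zeta<\pi/a$. It is bounded by $(-\infty,\lambda_2]$ and by the arc $\mathcal C=G^{-1}((-\infty,0))$. This arc joins $\lambda_2$ to $i\infty$ and is asymptotic to the imaginary axis. Let $M(w)=2m-\bar w$ be the reflection in the line $\Re w=m$. We claim that
\begin{align}
-\pi/a<\Im G(Mw)&<0&&\text{for }w\in\Omega\cup\mathcal C,\label{eq:into}\\
0<G(Mw)&<G(w)&&\text{for real }w<\lambda_1.\label{eq:real}
\end{align}

The numbers $\varphi_1/a$ and $\varphi_2/b$ are the averages of $\Im w/|w-t|^2$ for $t$ in the two segments. So $\Im G<0$ when $\Re w\ge(\lambda_2+\lambda_3)/2$. A point $w\in\Omega\cup\mathcal C$ thus has $\Re w<(\lambda_2+\lambda_3)/2\le m$. It follows that $\Im G(Mw)<0$ and that
\[
\varphi_2(Mw)\le\varphi_2(w)\le\tfrac ba\varphi_1(w)<\tfrac{\pi b}a .
\]
This proves \eqref{eq:into}. For \eqref{eq:real}, integrate $G'$ from infinity and use that $P(2m-t)>|P(t)|$ for $t<\lambda_1$.

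By \eqref{eq:into}, the relation $G(Tw)=\overline{G(Mw)}$ defines a holomorphic map $T:\Omega\to\Omega$. It extends continuously to $\overline\Omega$, and sends $\mathcal C$ into $\Omega$ and $(-\infty,\lambda_2]$ into $(-\infty,\lambda_1]$. Near infinity it agrees with a holomorphic germ $T(w)=w-2m+O(w^{-2})$. By \eqref{eq:Gstep}, for large $\Im z$ this germ satisfies
\begin{equation}\label{eq:Torbit}
T(w_{n+1})=w_n,\qquad T(Mw_n)=Mw_{n+1}.
\end{equation}

Every orbit of $T$ in $\overline\Omega$ tends to infinity, and hence has $\Re T^nw\to-\infty$. In $\Omega$ this follows from normality, since it holds on an open set. On the real boundary it follows from \eqref{eq:real}, which gives $Tw<w$. Therefore
\[
V(G(w))=\lim_{n\to\infty}\Im T^n(w)
\]
defines a positive harmonic function $V$ on the strip $0<\Im\zeta<\pi/a$. It is continuous on the closed strip except at $\zeta=0$. It vanishes on $(0,\infty)$ and on $\Im\zeta=\pi/a$, and it tends to zero at both ends.

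Thus $V$ is the Poisson integral of a positive measure on $(-\infty,0]$. The Poisson kernel of a strip decreases with the horizontal distance, so
\begin{equation}\label{eq:monotone}
V(\zeta)\text{ is strictly decreasing in }\Re\zeta\quad\text{for }\Re\zeta\ge0,\ 0<\Im\zeta<\pi/a .
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:inner}}

If $m=(\lambda_2+\lambda_3)/2$ and $b>a$, let $\mathcal O=(\C\setminus\R)\cup(\lambda_2,\lambda_3)$, and continue $G$ from $\HH$ across the segment by $G(w)=\overline{G(\bar w)}-2\pi i/b$. In the other cases let $\mathcal O=\HH$. Let $\Pi$ be the component of
\[
\big\{w\in\mathcal O:\ \Re w<m,\quad \Im G(w)\in(-\tfrac\pi a,0),\quad \Im G(Mw)\in(-\tfrac\pi a,0)\big\}
\]
that contains the region between $\mathcal C$ and $\Re w=m$ near $i\infty$. On $\Pi$ consider the harmonic function
\[
u(w)=V\big(\overline{G(w)}\big)-V\big(\overline{G(Mw)}\big).
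\]

By \eqref{eq:wasym}, the points of $\Pi$ near $i\infty$ are of the form $w_0(z)$. By \eqref{eq:Gstep} and \eqref{eq:Torbit}, the two terms of $u(w_0)$ are the limits of $\Im w_n$ as $n\to+\infty$ and as $n\to-\infty$. Hence
\begin{equation}\label{eq:u}
u(w_0(z))=2m\Im(z^+-z).
\end{equation}
In particular $u\to0$ at $i\infty$, and $u$ is bounded on $\Pi$.

The function $u$ vanishes on $\Re w=m$. It also vanishes on $\mathcal C$, where it equals $V(G(w))-V(G(Tw))$. Call \emph{floor} the rest of the boundary of $\Pi$, leaving out $\infty$ and the points $\lambda_j$. The floor is not empty, because $\mathcal C$ does not separate the half-plane $\Re w<m$ and $\Pi$ does not meet $\Omega$. We check that $u$ has a strict sign on the floor in each of the cases allowed by \eqref{eq:types}.

\begin{enumerate}
\item \emph{$m=\lambda_3$ and $b>a$.} On $\HH$ we have $\Im G>-\pi/b>-\pi/a$, so the floor is $(\lambda_2,\lambda_3)$. There $G(Mw)>0$ and $\Im G(w)=-\pi/b$. Thus $u>0$.

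\item \emph{$m=\lambda_3$ and $a/2\le b<a$.} Here $\varphi_2(Mw)<\pi/2$, so $\Im G(Mw)>-\pi/(2b)\ge-\pi/a$. The floor therefore lies in $\HH\cap\{\Im G(w)=-\pi/a\}$, and $u<0$.

\item \emph{$m=(\lambda_2+\lambda_3)/2$ and $b<a$.} For $w\in\HH$ with $\Re w<m$ we have $\varphi_2(Mw)=\varphi_2(w)$ and $\varphi_1(Mw)<\varphi_1(w)$. So $\Im G(Mw)<\Im G(w)$. The floor lies in $\HH\cap\{\Im G(Mw)=-\pi/a\}$, and $u>0$.

\item \emph{$m=(\lambda_2+\lambda_3)/2$ and $b>a$.} The floor does not meet $\HH\cup(\lambda_2,\lambda_3)$, where $\Im G\ge-\pi/b$. In the lower half-plane $\Im G<0$, and the inequality of case 3 is reversed. So the floor points there satisfy $\Im G(w)=-\pi/a<\Im G(Mw)$, and $u<0$.

The lower side of $(\lambda_1,\lambda_2)$ is not on the floor, since $\Im G<-\pi/a$ there. Just below $(-\infty,\lambda_1)$ we have $\Im G<-2\pi/b$, so this ray can meet the floor only if $b>2a$. In that case $u=V(\zeta_1+2\pi i/b)-V(\zeta_2+2\pi i/b)$ on the ray, with $\zeta_1>\zeta_2>0$ by \eqref{eq:real}. Then $u<0$ by \eqref{eq:monotone}.
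\end{enumerate}

By the maximum principle for bounded harmonic functions, $u$ has a strict sign throughout $\Pi$. By \eqref{eq:wasym} and \eqref{eq:u}, $\Im(z^+-z)$ then has a strict sign for $-0.45\le\Re z\le-0.05$ and large $\Im z$.

So $z^+-z$ is not identically zero. Its first term is a non-zero multiple of $e^{2\pi inz}$ for some $n\ge1$. If $n\ge2$, the imaginary part of this term takes both signs on every horizontal interval longer than $\frac14$, and so does $\Im(z^+-z)$ for large $\Im z$. Hence $n=1$, and $\Theta\ne0$ by Lemma \ref{lem:area}. \qed

\section{Construction of the invariant manifolds}\label{sec:manifolds}

We prove Theorem \ref{thm:graphs} by a graph transform. It suffices to construct $\psi^{\mathrm u}$, because $F^{-1}$ again has the form \eqref{eq:pendulum} in the coordinates $(2\pi-\theta,p)$.

Write $\theta=\theta_1+i\theta_2$. We have $vv'=\varepsilon^2\sin\theta$, and on $\DD$
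\[
|v'|\le\sigma,\qquad C^{-1}\sigma\min(1,|\theta|)\le|v|\le2\sigma .
\]
Moreover,
\begin{equation}\label{eq:expand}
\Re v'+\theta_1\Re v=\sigma\Big(\cos\frac{\theta_1}2+2\theta_1\sin\frac{\theta_1}2\Big)\ge\sigma\qquad\text{for }|\theta_1|\le\frac{3\pi}2 .
\end{equation}

The vector field $v$ points out of $\DD$ at an angle that is bounded below. Indeed, on the sides $\theta_1=\pm\frac{3\pi}2$ we have $\pm\Re v=\sqrt2\,\sigma$. On the other two sides, the derivative of $|\theta_2|+\theta_1^2$ along $v$ is $2(\Re v'+\theta_1\Re v)+o(\sigma)\ge\sigma$. So there is an absolute constant $c_2>0$ such that, for small $\sigma_0$ and all $\hat\theta\in\DD$, the disc
\[
D(\hat\theta)=\{|\theta-\hat\theta+v(\hat\theta)|\le c_2|v(\hat\theta)|\}
\]
is contained in $\DD$.

Fix a small $\delta_1\le\delta e^{-9\pi^2/4}$. Let $\mathcal K$ be the set of holomorphic functions $g$ on $\DD$ that are real on the real axis and satisfy $|g(\theta)|\le\delta_1e^{\theta_1^2}$. It is convex, and compact for locally uniform convergence.

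Let $g\in\mathcal K$, $p=v(1+g)$ and $(\hat\theta,\hat p)=F(\theta,p)$. Put $\mu=\sigma_0+o(1)$. The remainders in \eqref{eq:pendulum} vanish at the origin, so Cauchy estimates give $r_1=O(\sigma|v|)$ and $r_2=O(\mu\sigma|v|)$. Therefore
\begin{gather*}
\hat\theta=\theta+v\,(1+g+O(\sigma)),\qquad \hat p=v\,(1+g+v'+O(\mu\sigma)),\\
v(\hat\theta)=v\,\big(1+v'(1+g)+O(\sigma^2)\big),
\end{gather*}
where $v,v',g,\sigma$ are evaluated at $\theta$.

If $\delta_1$ and $\sigma_0$ are small, Rouch\'e's theorem shows that each $\hat\theta\in\DD\setminus\{0\}$ has exactly one preimage $\theta\in D(\hat\theta)$. It depends holomorphically on $\hat\theta$ and continuously on $g$. Define $\hat g$ by $\hat p=v(\hat\theta)(1+\hat g(\hat\theta))$. Dividing the last two expansions gives
\[
\hat g(\hat\theta)=g\,(1-2v')-v'g^2+O(\mu\sigma).
\]
Also $\hat\theta_1^2=\theta_1^2+2\theta_1\Re v+O(\delta_1\sigma+\sigma^2)$. By \eqref{eq:expand},
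\[
|\hat g(\hat\theta)|\,e^{-\hat\theta_1^2}\le\delta_1\big(1-2\sigma+C\delta_1\sigma\big)+C\mu\sigma .
\]
The right-hand side is at most $\delta_1$ if we choose first $\delta_1$, then $\sigma_0$, and then $1/q$ small enough.

The singularity of $\hat g$ at $0$ is thus removable, and $g\mapsto\hat g$ is a continuous self-map of $\mathcal K$. By the Schauder--Tychonoff theorem it has a fixed point $g$. Set $\psi^{\mathrm u}=v(1+g)$. Every point of its graph is the image under $F$ of a point of the graph. For real $\theta$ the backward orbit converges monotonically to the origin, so the real graph is an arc of the unstable manifold. \qed

\appendix
\section{Two auxiliary lemmas}

\subsection{Proof of Lemma \ref{lem:isotropic}}\label{app:iso}

We label chords by their directions, as in \cite{BM17}. An isotropic point is not on the line at infinity. In affine coordinates whose axes point to $I$ and $J$, the curve is the graph of a function $\phi(X)=X^2+O(X^3)$. The reflection law says that the product of the slopes of two consecutive chords is the square of the slope of the tangent.

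Since $m=\frac12$, the function $r(x)=\sqrt{\phi'(X(x))}$ is a holomorphic coordinate on a small disc $D$ around $x^\circ$. For a short chord $(x,y)$ with $x\neq x^\circ$, let $\tilde x=x+\frac y2+O(y^2)$ be the nearby point where the tangent is parallel to the chord. By \eqref{eq:map}, along an orbit
\begin{equation}\label{eq:tilde}
\tilde x_{n+1}-\tilde x_n=y_n+O(y_n^3),\qquad\tilde x_{n+1}-2\tilde x_n+\tilde x_{n-1}=O(y_n^4).
\end{equation}

Put $r_n=r(\tilde x_n)$. The $n$-th chord has slope $r_n^2$, and the tangents at its ends have slopes $s=r_{n-1}r_n$ and $s'=r_nr_{n+1}$. The slope of a chord is a symmetric holomorphic function of $(s,s')$ that equals $s$ on the diagonal. So it has the form $\frac12(s+s')+(s-s')^2\mathcal N(s,s')$, with $\mathcal N$ holomorphic near $(0,0)$. Dividing by $r_n$, we obtain
\[
r_{n+1}-2r_n+r_{n-1}=-2r_n(r_{n+1}-r_{n-1})^2\,\mathcal N(r_{n-1}r_n,r_nr_{n+1}).
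\]
This determines $r_{n+1}$ holomorphically near the origin. It therefore defines a holomorphic map $\tilde f$ on the whole disc, in the variables $(\tilde x_n,\tilde x_{n+1}-\tilde x_n)$. By \eqref{eq:tilde}, its remainder vanishes to fourth order in the step over $D\setminus\{x^\circ\}$, and hence over $D$. \qed

\subsection{Proof of Lemma \ref{lem:box}}\label{app:box}

Let $\tau(z,\eta)=(z+1,\eta)$. By \eqref{eq:map}, on $B_{K+10}$ we have $f=\tau+g$ with $\|g\|=O(q^{-2})$ in the supremum norm. We remove $g$ by a Newton iteration.

Suppose that $f=\tau+g$ on $B_{K'}$, with $g$ real-analytic. For $0<\Re z<1$ define
\[
u(z,\eta)=\frac1{2i}\int_{-i(h+K')}^{i(h+K')}g(s,\eta)\cot\pi(s-z)\,ds .
\]
Deforming the contour shows that $u$ continues analytically and that $u\circ\tau-u=g$. This equation extends $u$ horizontally. The function $u$ is real-analytic, and for $0<d\le1$ it satisfies $\|u\|\le Cq\|g\|/d$ on $B_{K'-d}\cup\tau(B_{K'-d})$.

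We have $f\circ(\mathrm{Id}+u)=(\mathrm{Id}+u)\circ\tau+g\circ(\mathrm{Id}+u)-g$. If $q\|g\|/d^2$ is small, Cauchy estimates give
\[
(\mathrm{Id}+u)^{-1}\circ f\circ(\mathrm{Id}+u)=\tau+\tilde g,\qquad q\|\tilde g\|\le C\,(q\|g\|)^2/d^2\quad\text{on }B_{K'-3d}.
\]
We iterate with $d=2^{-j}$, $j\ge0$. Initially $q\|g\|=O(1/q)$, so for large $q$ the errors decrease quadratically. The composed changes of variables converge on $B_{K+2}$ to a map $\mathrm{Id}+O(1/q)$ that conjugates $\tau$ to $f$. Its inverse gives the coordinates $(Z,Y)$. \qed

\end{document}
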